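\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\trop}{\mathrm{trop}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\const}{const}
\DeclareMathOperator{\dlog}{dlog}

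\title[Positive models of log Calabi--Yau varieties]{Positive models and the dual complex of log Calabi--Yau varieties of cluster type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every affine log Calabi--Yau variety of cluster type has a canonical positive model. The transition maps between its tori can be replaced by subtraction-free birational maps over $\Q$ with the same tropicalisations, compatibly with all automorphisms. Every regular function is replaced by one which, in every chart, is a Laurent polynomial with non-negative integer coefficients and the same Newton polytope. Consequently the dual complex bounds a canonical ball, on whose interior the whole automorphism group acts real-analytically.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The dual complex of a log Calabi--Yau (logCY) pair $(X,\Delta)$ parametrises its log canonical places. It is the expected boundary at infinity of the base of an SYZ fibration on $U=X\setminus\Delta$. Koll\'ar and Xu asked whether it is always an orthogonal quotient of a sphere, and obtained positive answers in low dimension \cite{KX}. Mauri confirmed the prediction for dlt pairs on Mori fibre spaces whose Picard number or base dimension is at most two \cite{Mau}; see also \cite{MM}. The homeomorphism type, however, says little about symmetries. The group $\Aut(U)$ is often infinite, and it acts on the dual complex by piecewise linear maps with complicated dynamics \cite{Liu}.

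For cluster varieties, positivity explains both the sphere and its symmetries. Transition maps between cluster tori are subtraction-free, and cluster variables are Laurent polynomials \cite{FZ} with non-negative coefficients \cite{LS,GHKK}. The positive real points then form a cell, which generalises Teichm\"uller space, and the tropical sphere is its Thurston boundary \cite{FG1,FG2}.

The birational counterpart of cluster varieties is the much larger class of varieties \emph{of cluster type} \cite{Cor,EFM,Mor}. They are also built from tori, but there is no exchange matrix and the transition maps have arbitrary complex coefficients. They need not even have a real structure (Example \ref{example}). Our main result is that positivity holds for all of them, after a canonical change of coefficients.

\begin{thm}\label{main}
Let $U$ be a normal complex affine variety of dimension $n$ such that:
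\begin{enumerate}[label=(\roman*)]
\item (logCY) $U$ has canonical singularities and a nowhere vanishing volume form with at most logarithmic poles at infinity;
\item (cluster type) $U$ admits a \emph{chart}, i.e.\ a birational morphism $\Gm^n\to U$.
\end{enumerate}
Then there are birational self-maps $\mu_{\iota'\iota}$ of $\Gm^n$, for all pairs of charts $\iota,\iota'$, and Laurent polynomials $F^+_\iota$, for all charts $\iota$ and all non-zero $F\in\cO(U)$, with the following properties.
\begin{enumerate}
\item (Positive atlas) The maps $\mu_{\iota'\iota}$ are subtraction-free, $\mu_{\iota\iota}=\mathrm{id}$, and $\mu_{\iota''\iota'}\circ\mu_{\iota'\iota}=\mu_{\iota''\iota}$.
\item (Tropicalisation) The maps $\mu_{\iota'\iota}$ and $\iota'^{-1}\circ\iota$ have the same tropicalisation.
\item (Laurent positivity) $F^+_\iota$ has non-negative integer coefficients and the same Newton polytope as $F\circ\iota$. Moreover $F^+_\iota=F^+_{\iota'}\circ\mu_{\iota'\iota}$.
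\item (Equivariance) For $g\in\Aut(U)$ we have $\mu_{g\iota',g\iota}=\mu_{\iota'\iota}$ and $F^+_{g\iota}=(F\circ g)^+_\iota$.
\end{enumerate}
\end{thm}

The theorem follows from Theorem \ref{lifting}, applied to the algebra of Theorem \ref{algebra} and Proposition \ref{pointed}. The pieces are assembled in \S\ref{secmodel}. It applies to every cluster type pair on a variety of Fano type; see \S\ref{pairs}. For the dual complex $\cD(U)$ it has the following consequence.

\begin{cor}\label{ball}
The dual complex $\cD(U)$ is the boundary of a canonical closed $n$-ball, and the action of $\Aut(U)$ on $\cD(U)$ extends continuously to this ball. On the interior $\R^n_{>0}$ the group acts by subtraction-free birational maps. The action of any finite subgroup on the interior is smoothly conjugate to an orthogonal representation.
\end{cor}

\begin{table}[h]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
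 & on $U$ & on the positive model\\ \hline
transition maps & birational over $\C$ & subtraction-free over $\Q$\\
functions in a chart & coefficients in $\C$ & coefficients in $\N$\\
dual complex & lc places & Thurston boundary
\end{tabular}
\vspace{0.2cm}
\caption{A variety of cluster type and its positive model.}
\end{table}

We stress two limits of these results. They concern varieties of cluster type only. Moreover, the orthogonal action in Corollary \ref{ball} is on the open ball and not on its boundary, so the corollary does not answer the question of Koll\'ar and Xu.

The proof applies mirror symmetry twice. First we count formal discs in $U$, and obtain an algebra with a basis indexed by lc places and curve degrees (\S\S\ref{secdiscs}--\ref{secalgebra}). Each chart of $U$ gives a degeneration of the spectrum of this algebra to a torus. Next we count rational curves in that spectrum (\S\ref{secpointed}). Each degeneration expresses the counts as constant terms of products of positive Laurent polynomials. The counts do not depend on the degeneration, and a Legendre transform turns this into a birational identity between the Laurent polynomials. No factorisation of the transition maps into mutations is used.

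Several ideas come from earlier work. Iterating the mirror construction is part of the programme of Gross, Hacking and Keel \cite{GHK}. For smooth $U$ containing a torus, the mirror algebra and its degeneration to a torus are due to Keel and Yu \cite{KY}. Other constructions are given in \cite{GS,KWY}, and Budur uses fusion of formal loops \cite{Bud}. We give a direct construction which allows singularities, and we need no comparison with these. Laurent polynomials attached to toric degenerations, and the enumerative meaning of their constant terms, are familiar in symplectic geometry \cite{NNU,Ton}. For the minimum of a positive Laurent polynomial see \cite{Gal}. The fixed point argument in Corollary \ref{ball} follows Kerckhoff \cite{Ker} and, for cluster varieties, Ishibashi \cite{Ish}.

\section{Notation: birational dictionary}

\subsection{} Let $U$ be as in Theorem \ref{main}, with volume form $\Omega$, and put $A=\cO(U)$. Let $Y^\circ\to U$ be a resolution, and let $Y$ be a smooth projective compactification of $Y^\circ$ with simple normal crossing boundary $D$. Then $\Omega$ is a section of $K_Y+D$. We denote its zero divisor by $Z$, and set $\cT=T_Y(-\log D)$.

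Let $\cE$ be the set of prime divisors of $Y^\circ$ not contained in $Z$. As a set of valuations it does not depend on $Y$, so $\Aut(U)$ acts on it.

\subsection{}\label{charts} Let $\iota\colon T=\Gm^n\to U$ be a chart, with coordinates $z_1,\dots,z_n$. The form $\iota^*\Omega$ is regular with logarithmic poles, so it is a multiple of $\dlog z_1\wedge\dots\wedge\dlog z_n$. The prime divisors of $T$ belong to $\cE$. The remaining elements of $\cE$ form a finite set $\cE_\iota$. They have no centre on $T$, since $\Omega$ vanishes along divisors exceptional over $T$.

For $p\in\Z^n$, let $v_p$ be the monomial valuation with $v_p(z_j)=p_j$. The $v_p$ with $p\ne0$ are the integral multiples of the divisorial valuations along which $\Omega$ has a pole. In particular they have no centre on $U$, and the set $B=\{v_p\}$ does not depend on the chart. Two identifications $B\simeq\Z^n$ differ by the tropicalisation of the transition map. The \textbf{dual complex} is $\cD(U)=(\R^n\setminus0)/\R_{>0}$, with these identifications.

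\subsection{}\label{pairs} Let $(X,\Delta)$ be a cluster type pair \cite{EFM,Mor} with $X$ of Fano type. Let $(X',\Delta')$ be the ample model of $\Delta$, taken on a small $\Q$-factorialisation. Then $X'$ is klt and $K_{X'}+\Delta'\sim0$. Hence $U=X'\setminus\Delta'=\Spec\cO(X\setminus\Delta)$ satisfies the hypotheses of Theorem \ref{main}. By crepant birational invariance \cite{dFKX}, $\cD(U)$ is the dual complex of $(X,\Delta)$.

\section{Notation: positive maps and formal series}

\subsection{} A map defined on $\Z^\rho$ is \textbf{piecewise linear} (PL) if it is linear on the cones of a complete rational fan. We extend such maps to $\R^\rho$. The \textbf{tropicalisation} of a non-zero Laurent polynomial $F=\sum c_mz^m$ is
\[F^{\trop}(q)=\min\{\langle m,q\rangle: c_m\neq0\}.\]
It determines the Newton polytope. The definition extends to ratios, and componentwise to maps.

A rational map is \textbf{subtraction-free} if its components are ratios of non-zero Laurent polynomials with coefficients in $\N=\Z_{\ge0}$. For such a map $\mu$,
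\begin{equation}\label{bounded}
-\log\mu(e^{-\xi})-\mu^{\trop}(\xi)\quad\text{is bounded on }\R^\rho.
\end{equation}

\subsection{} Suppose that $F$ has non-negative coefficients and that $0$ is an interior point of its Newton polytope. Then $\log F$ is a proper function of $\log z$ with positive definite Hessian. Writing $\const$ for the constant term, we have
\begin{equation}\label{cramer}
\limsup_{k\to\infty}\ \const(F^k)^{1/k}=\min_{\R^\rho_{>0}}F.
\end{equation}
Indeed, at the minimum $z$ the numbers $c_mz^m/F(z)$ are the step probabilities of a random walk with finitely many steps and mean zero. Its return probabilities do not decay exponentially.

\subsection{} For a ring $P$ put $P\{s\}=\bigcup_eP[[s^{1/e}]]$. \textbf{Reduction} means taking the coefficient of $s^0$, and \textbf{small} means with reduction zero. If $L$ is an algebraically closed field of characteristic zero, so is $L\{s\}[1/s]$. Every unit of $L((\zeta))\{s\}$ factors uniquely as
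\begin{equation}\label{birkhoff}
\zeta^m a\,b,
\end{equation}
where $m\in\Z$, $a$ is a unit of $L[[\zeta]]\{s\}$, and $b-1$ is small and involves only negative powers of $\zeta$. To see this, divide by the reduction and take the logarithm.

\section{Positive charts of an algebra with a pointed basis}\label{secpointed}

This section is independent of $U$. Let $R$ be a commutative $\Q$-algebra with a basis $(e_q)_{q\in Q}$.

\begin{defn}
A \textbf{pointing} is a bijection $\alpha\colon Q\to\Z^\rho$ such that, after identifying $Q$ with $\Z^\rho$, we have $e_0=1$ and
\[e_qe_{q'}\in e_{q+q'}+\sum_{d\in\N^\rho\setminus0}\Q\, e_{q+q'+d}.\]
Fix a non-empty set of pointings, any two of which differ by a PL map. A \textbf{bound} is a PL function $h\colon Q\to\Z$ such that $h(q'')\ge h(q)+h(q')$ whenever $e_{q''}$ occurs in $e_qe_{q'}$.
\end{defn}

The coordinates $\alpha_j$ of a pointing are bounds. Every bound is concave in every pointing.

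\begin{thm}\label{lifting}
Suppose that there is a bound $h_0$ with $h_0(q)<0$ for all $q\neq0$. Then to each pointing $\alpha$ and each bound $h$ is attached a Laurent polynomial $\Theta^\alpha_h\in\N[z_1^{\pm1},\dots,z_\rho^{\pm1}]$ such that:
\begin{enumerate}
\item $(\Theta^\alpha_h)^{\trop}=h\circ\alpha^{-1}$;
\item if $h\circ\alpha^{-1}=\langle m,\cdot\rangle$ is linear, then $\Theta_h^\alpha=z^m$;
\item $\Theta^\alpha_h=\Theta^\beta_h\circ\Phi_{\beta\alpha}$ for all pointings $\alpha,\beta$, where $\Phi_{\beta\alpha}=(\Theta^\alpha_{\beta_1},\dots,\Theta^\alpha_{\beta_\rho})$.
\end{enumerate}
In particular $\Phi_{\alpha\alpha}=\mathrm{id}$, the maps $\Phi_{\beta\alpha}$ satisfy the cocycle condition, and $\Phi_{\beta\alpha}^{\trop}=\beta\circ\alpha^{-1}$.
\end{thm}

\subsection{The degeneration} Identify $Q$ with $\Z^\rho$ by $\alpha$, and let $\varepsilon_1,\dots,\varepsilon_\rho$ be the standard basis. Lowest terms show that $R$ is a domain and that the $e_{\varepsilon_j}$ are algebraically independent. The spans of the $e_q$ with $h_0(q)\ge-k$ form a multiplicative filtration with dimensions $O(k^\rho)$. Hence $\Frac R$ is algebraic over $\Q(e_{\varepsilon_1},\dots,e_{\varepsilon_\rho})$.

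Put
\[\tilde e_q=s^{-(q_1+\dots+q_\rho)}e_q,\qquad x_j=\tilde e_{\varepsilon_j},\qquad R_s=\bigoplus_q\Q[s]\,\tilde e_q .\]
Then $R_s$ is a flat $\Q[s]$-algebra with $R_s/(s)=\Q[\Z^\rho]$. Its $s$-adic completion is therefore $\Q[x^{\pm1}][[s]]$. We write $E_q(x)=x^q+O(s)$ for the image of $\tilde e_q$.

\subsection{Local counts} Fix a bound $h$, a vector $m\in\Z^\rho$, and a $\rho$-tuple $a$ of units of $\C[[\zeta]]\{s\}$. A \textbf{solution} for $(h,m,a)$ is a $\rho$-tuple $b$ of series as in \eqref{birkhoff} such that
\begin{equation}\label{solution}
E_q(\zeta^mab)\in\zeta^{h(q)}\,\C[[\zeta]]\{s\}\qquad\text{for all }q.
\end{equation}
Here $\zeta^mab=(\zeta^{m_j}a_jb_j)_j$. By reduction, a solution can exist only if $\langle m,\cdot\rangle\ge h$, which leaves finitely many $m$. Taking $q=\varepsilon_j$, we see that $b_j$ is a polynomial in $\zeta^{-1}$ of degree at most $m_j-h(\varepsilon_j)$.

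\begin{lem}\label{local}
There are $c_{h,m}\in\N$, $\epsilon>0$, and a non-zero polynomial $P$ over $\Q$ in finitely many Taylor coefficients of the reduction $\bar a$, with the following property. If $P(\bar a)\neq0$, every lift $a$ of $\bar a$ has exactly $c_{h,m}$ solutions $b^i(a)$. They can be numbered so that $a\equiv a'\bmod s^k$ implies $b^i(a)\equiv b^i(a')\bmod s^{k+\epsilon}$.
\end{lem}

\begin{proof}
We may assume $\langle m,\cdot\rangle\ge h$. Take $a_j=\sum_la_{jl}\zeta^l$ with indeterminate coefficients, and put $\cA=\Q[a_{jl},a_{j0}^{-1}]$. Let $y$ denote the finitely many unknown coefficients of $b$. The equations are the coefficients of $\zeta^l$, for $l<h(q)$, in $a^{-q}E_q(\zeta^mab)$. They lie in $\cA[[s,y]]$.

Modulo $s$, the equations for $q=-\varepsilon_j$ are polynomials in $y$, and they say that $b_j^{-1}$ is a polynomial in $\zeta^{-1}$. Over a field this forces $b_j=1$. So a power of each unknown lies in the ideal generated by $s$ and the equations. The quotient of $\cA[[s,y]]$ by the closed ideal generated by the equations is thus finite over $\cA[[s]]$. In this quotient all the unknowns are roots of one monic polynomial $G$ over $\cA[[s]]$.

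Let $L$ be an algebraic closure of $\Frac\cA$. The roots of $G$ lie in some $L[[s^{1/e}]]$. Their coefficients lie in a finitely generated $\cA$-algebra $\cA'\subset L$. Indeed, each root is a simple root of a derivative of $G$, and after finitely many steps Newton's recursion only divides by one fixed element of $L$.

Enlarge $\cA'$ by inverting the leading coefficients of finitely many series:
\begin{itemize}
\item the non-zero roots, and the differences of distinct roots;
\item for each tuple of small roots which does not satisfy the equations, the value of one violated equation.
\end{itemize}
After inverting some $P\neq0$, the algebra $\cA'$ is finite \'etale over $\cA[1/P]$. Let $c_{h,m}$ be the number of tuples of small roots which satisfy the equations.

Given $\bar a$ with $P(\bar a)\ne0$, extend the corresponding map $\cA\to\C$ to $\cA'$. By \'etaleness, each lift $a$ then defines a unique lift $\psi_a\colon\cA'\to\C\{s\}$, and $a\equiv a'\bmod s^k$ implies $\psi_a\equiv\psi_{a'}\bmod s^k$. Every solution for $a$ is the image of a tuple of roots of $G$. By the choice of $\cA'$, the solutions are exactly the images of the $c_{h,m}$ tuples above, and these images are distinct. Small roots are divisible by $s^{1/e}$, so we can take $\epsilon=1/e$.
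\end{proof}

We define
\[\Theta_h^\alpha=\sum_mc_{h,m}z^m.\]

\begin{proof}[Proof of Theorem \ref{lifting}(1) and (2)]
Suppose that $h=\langle m,\cdot\rangle$ on a cone of full dimension. Since $h$ is concave, (1) follows once we show that $c_{h,m}\geq1$.

Choose a basis $q_1,\dots,q_\rho$ of $\Z^\rho$ inside the cone. For $q=\sum k_jq_j$ put $y^q=\prod\tilde e_{q_j}^{\,k_j}$. These monomials form a topological basis of the completion of $R_s$. Let $V_t$ be the closed $\Q[[s]]$-span of the $y^q$ with $\langle m,q\rangle\ge t$. We claim that $\tilde e_q\in V_{h(q)}$ for all $q$.

Assume the claim modulo $s^k$. Since $h$ is a bound,
\[\tilde e_q\,y^{q_j}-\tilde e_{q+q_j}\in V_{h(q)+h(q_j)}\pmod{s^{k+1}}.\]
Starting from $q=0$, this proves the claim modulo $s^{k+1}$ on the monoid generated by the $q_j$, where $h$ is additive. As $h(q+q_j)\ge h(q)+h(q_j)$, it also shows that the claim for $q+q_j$ implies the claim for $q$. Every $q$ can be moved into the monoid by adding vectors $q_j$, so the claim follows.

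Take $\bar a$ with $P(\bar a)\neq0$, and substitute $(\zeta^m\bar a)^q$ for $y^q$. This sends $\tilde e_q$ into $\zeta^{h(q)}\C[[\zeta,s]]$. Factoring the images of the $x_j$ as in \eqref{birkhoff} gives a solution for some lift of $\bar a$. Thus $c_{h,m}\ge1$.

If $h$ is linear, the degree bound forces $b=1$, which proves (2).
\end{proof}

\subsection{Global counts}

\begin{prop}\label{global}
Let $H$ be a finite set of bounds containing the coordinates of two pointings $\alpha$ and $\beta$. If all entries of $k\in\N^H$ are large, then
\[\const\prod_{h\in H}(\Theta^\alpha_h)^{k_h}=\const\prod_{h\in H}(\Theta^\beta_h)^{k_h}.\]
\end{prop}

\begin{proof}
List each $h$ exactly $k_h$ times, as $h_1,\dots,h_N$. Let $K$ be an algebraically closed extension of the field of rational functions $K_0=\Frac(R)(\zeta_1,\dots,\zeta_N)$. Consider the homomorphisms
\[\varphi\colon R\to K\big[(\zeta-\zeta_1)^{-1},\dots,(\zeta-\zeta_N)^{-1}\big]\]
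whose value at $\zeta=\infty$ is the inclusion $R\subset K$, and which satisfy $\ord_{\zeta_i}\varphi(e_q)\ge h_i(q)$ for all $i$ and $q$. If there are finitely many for one $K$, they are algebraic over $K_0$, because $\Aut(K/K_0)$ permutes them. Their number is then independent of $K$. This problem does not mention a pointing, so it suffices to show that the number equals the left-hand side.

Choose $\zeta_1,\dots,\zeta_N,u_1,\dots,u_\rho\in\C$ algebraically independent over $\Q$, and take $K=\C\{s\}[1/s]$ with $|s|<1$. The map $\tilde e_q\mapsto E_q(u)$ embeds $K_0$ in $K$, since $R$ is algebraic over the subring generated by the $e_{\varepsilon_j}$.

\textbf{Step 1.} \emph{Every $\varphi$ is integral.} If some $\varphi(x_j)$ has a zero of absolute value greater than one, let $w$ be such a zero with $|w|$ maximal over all $j$. Otherwise put $w=1$. The $\varphi(x_j)$ are units of $\C[[s^{1/e}]][[w/\zeta]]$ for some $e$.

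The homomorphisms $\varphi$ and $\tilde e_q\mapsto E_q(\varphi(x))$ take values in $K[[1/\zeta]]$, and they agree at $\infty$ and on the $x_j$. By Hensel's lemma they are equal. So every $\varphi(\tilde e_q)$ is a series in $w/\zeta$ with integral coefficients.

If $|w|>1$, these series converge at $\zeta=w$, since the poles have absolute value one. Evaluation at $w$ gives a homomorphism $R_s\to\C\{s\}$ which kills some $x_j$. This is impossible, as $x_j$ is a unit modulo $s$. Hence $w=1$, and the partial fraction expansions of all $\varphi(\tilde e_q)$ have coefficients in $\C[[s^{1/e}]]$.

\textbf{Step 2.} \emph{Localisation at the poles.} The reduction of $\varphi(x_j)$ is a unit of $\C[(\zeta-\zeta_i)^{-1}]_i$. Grouping the zeros of $\varphi(x_j)$ by their reductions, we can write uniquely
\[\varphi(x)=u\prod_{i=1}^N(\zeta-\zeta_i)^{m_i}b_i,\qquad\sum_im_i=0.\]
Here $m_i\in\Z^\rho$, and $b_i$ is a tuple of polynomials in $(\zeta-\zeta_i)^{-1}$ with constant term $1$ and small other coefficients. The condition at $\zeta_i$ says that $b_i$ is a solution for $(h_i,m_i,a_i)$ in the variable $\zeta-\zeta_i$, where
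\[a_i=u\prod_{i'\neq i}(\zeta-\zeta_{i'})^{m_{i'}}b_{i'}.\]
Conversely, suppose that these conditions hold for all $i$. Then each $E_q(\varphi(x))\in\C[(\zeta-\zeta_i)^{-1}]_i[[s^{1/e}]]$ has poles of bounded order. So it is a rational function, and we recover $\varphi$.

\textbf{Step 3.} \emph{The count.} If $h_i=\alpha_j$, then necessarily $m_i=\varepsilon_j$. Suppose that every $k_{\alpha_j}$ exceeds $d$. Then the $j$-th component of each $\bar a_i$ has a factor $u_j\prod(\zeta-\zeta_{i'})$ of degree $d$ whose parameters occur nowhere else in $\bar a_i$. Hence the Taylor coefficients of $\bar a_i$ up to order $d$ are algebraically independent. For $d$ large in terms of $H$, Lemma \ref{local} therefore applies at every $\zeta_i$.

Fix $(m_i)$, and choose one of the $c_{h_i,m_i}$ branches at each $\zeta_i$. The conditions become a fixed point equation for $(b_1,\dots,b_N)$. It is an $s$-adic contraction, so it has exactly one solution. Different choices of branches give different solutions. The total number is
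\[\sum_{m_1+\dots+m_N=0}\ \prod_ic_{h_i,m_i}=\const\prod_i\Theta^\alpha_{h_i}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{lifting}(3)]
Let $H$ consist of the given bound, of $h_0$, and of the coordinates of $\alpha$ and $\beta$. Let $C\subset\R_{>0}^H$ be the open cone of those $k$ for which $\sum k_hh$ is negative away from the origin. It is non-empty thanks to $h_0$. By (1), for $k\in C$ the function $\sum k_h\log\Theta_h^\alpha$ is proper in $\log z$, with positive definite Hessian. Let $z^\alpha(k)$ be its minimiser and $g^\alpha(k)$ its minimum. Both are smooth in $k$, and
\[\frac{\partial g^\alpha}{\partial k_h}=\log\Theta^\alpha_h(z^\alpha(k)).\]

By Proposition \ref{global} and \eqref{cramer}, $g^\alpha=g^\beta$ at integral points of $C$. By homogeneity and continuity they agree on $C$. Differentiating gives
\[\Theta^\alpha_h(z^\alpha(k))=\Theta^\beta_h(z^\beta(k))\qquad(h\in H).\]
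For $h=\beta_j$ this reads $z^\beta(k)=\Phi_{\beta\alpha}(z^\alpha(k))$. So (3) holds at all the points $z^\alpha(k)$.

Since $\Theta^\alpha_{\alpha_j}=z_j$, varying the $k_{\alpha_j}$ adds an arbitrary small linear function of $\log z$. Hence the points $z^\alpha(k)$ fill an open subset of $\R^\rho_{>0}$, which is Zariski dense.
\end{proof}

\section{Generalities on formal discs in logCY varieties}\label{secdiscs}

We return to $U$. Let $L\supset\C$ be an algebraically closed field. Derivations are always $\C$-linear, and they act on series coefficient by coefficient.

\subsection{Generic loops} A \textbf{loop} is a $\C$-embedding $\gamma\colon\C(U)\to L((\zeta))$. It extends to an arc $\Spec L[[\zeta]]\to Y$, and every derivation $\delta$ of $L$ defines a section $\delta\gamma$ of $\gamma^*\cT$. Fix a chart and write $\gamma(z_j)=\zeta^{p_j}\cdot(\text{unit})$. We call $\gamma$ \textbf{generic of type $p$} if all Taylor coefficients of these $n$ units are algebraically independent over $\C$. In that case $\ord\circ\gamma=v_p$.

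\begin{lem}\label{generic}
A loop is generic if and only if its arc avoids $Z$ and every section of $\gamma^*\cT$ has the form $\delta\gamma$. In that case the forms $\dlog F$, for $F\in A\setminus0$, are sections of $\gamma^*\cT^\vee$ and generate it. In particular, genericity does not depend on the chart.
\end{lem}

\begin{proof}
In characteristic zero, a family of elements is algebraically independent if and only if derivations can take arbitrary values on it. If $\gamma$ is generic, the sections $\delta\gamma$ therefore fill the lattice dual to the $\dlog z_j$. The form $\Omega$ is a unit on this lattice and is integral on $\gamma^*\cT$. So the two lattices agree and the arc avoids $Z$.

Conversely, $\dlog F(\delta\gamma)=\delta\gamma(F)/\gamma(F)$ lies in $L[[\zeta]]$ for all $F\in\C(U)^\times$. Hence the $\dlog F$ are sections of $\gamma^*\cT^\vee$. The $\dlog z_j$ form a basis, since their wedge product is a constant multiple of $\Omega$. So the $\delta\log\gamma(z_j)$ can be prescribed arbitrarily, and $\gamma$ is generic. The last claims follow because each $z_j$ is a ratio of elements of $A$.
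\end{proof}

\subsection{Discs} Fix a generic loop $\gamma$ of type $r\in B$. Choose $x_1,\dots,x_n\in A$ such that the $\dlog x_j$ form a basis of $\gamma^*\cT^\vee$, and write $\gamma(x_j)=\zeta^{m_j}\bar a_j$ with $\bar a_j$ a unit. The coefficients of $\bar a$ are algebraically independent. Let $L_0\subset L$ be the algebraic closure of the field they generate over $\C$.

Let $\zeta_1,\dots,\zeta_k\in s\C[s]$, possibly with repetitions, and put $\Pi=\prod(\zeta-\zeta_i)$. A \textbf{disc} lifting $\gamma$ with \textbf{poles} $\zeta_i$ is a $\C$-algebra homomorphism
\[f\colon A\to L[[\zeta]]\{s\}[1/\Pi]\subset L((\zeta))\{s\}\]
with reduction $\gamma$. Write $f(x_j)=\zeta^{m_j}a_jb_j$ as in \eqref{birkhoff}. The disc is \textbf{normalised} if $a=\bar a$.

Put $K=L\{s\}[1/s]$ and $\cR=L[[\zeta]]\{s\}[1/s]$. By Weierstrass preparation, $\cR$ is a union of principal ideal domains, and its maximal ideals correspond to the small elements $w\in K$. A disc extends to a morphism $f\colon\Spec\cR\to Y$, which maps the complement of the poles to $Y^\circ$. Let $\gamma_w\colon\C(U)\to K((\zeta-w))$ be its expansion at $w$, and put $\cT_w=\gamma_w^*\cT$. For a section $\sigma$ of $f^*\cT$, possibly with finitely many poles, let $\sigma_+\in\cR^n$ be the part of $(\dlog x_j(\sigma))_j$ with non-negative powers of $\zeta$.

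\begin{prop}\label{rigid}
Let $f$ be a normalised disc.
\begin{enumerate}
\item $f$ avoids $Z$, and $\sigma\mapsto\sigma_+$ is a bijection from regular sections of $f^*\cT$ to $\cR^n$.
\item The coefficients of $f$ lie in $L_0$.
\item If all poles equal $0$, then $f=\gamma$.
\item If $w$ is a pole, every element of $\cT_w$ has the form $\delta\gamma_w$ for a derivation $\delta$ of $K$. Otherwise, every element has the form $\delta\gamma_w+c\,\partial_\zeta\gamma_w$ with $c\in K$.
\end{enumerate}
\end{prop}

\begin{proof}
A derivation $\delta$ of $L$ acts on $\cR$ and kills each $\zeta-\zeta_i$. It therefore gives a regular section $\delta f$ of $f^*\cT$, and $(\delta f)_+=\delta\log\bar a$.

Choose $\delta_1,\dots,\delta_n$ such that the $\delta_j\log\bar a$ form the standard basis. Then $\Omega(\delta_1f,\dots,\delta_nf)$ lies in $\cR\cap L((\zeta))\{s\}=L[[\zeta]]\{s\}$. Its reduction is a unit of $L[[\zeta]]$, so it is a unit. Hence $f$ avoids $Z$, and the $\delta_jf$ form a basis of $f^*\cT$. In this basis $\sigma\mapsto\sigma_+$ is the identity plus a small operator. This proves (1).

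If $\delta$ kills $L_0$, then $(\delta f)_+=0$, so $\delta f=0$. This gives (2). If all poles are $0$, the same argument applies to $s\,\partial/\partial s$, which gives (3).

By (1), every regular section of $f^*\cT$ equals $\delta f$ for a series $\delta=\sum_is^i\delta^{(i)}$ of derivations of $L$. Such a $\delta$ is a derivation of $K$, and the expansion of $\delta f$ at $w$ is $\delta\gamma_w-\delta(w)\partial_\zeta\gamma_w$. At a pole $\delta(w)=0$. Regular sections realise every finite jet at $w$, so (4) holds modulo each power of $\zeta-w$.

The Taylor coefficients in (4) are obtained by pairing $\delta$, or $(\delta,c)$, with fixed elements of $\Omega_{K/\C}$, or of $\Omega_{K/\C}\oplus K$. We have just shown that these elements are linearly independent. So all their values can be prescribed at once.
\end{proof}

Let $\Gamma_L$ be the group of automorphisms of $L\{s\}$ induced by continuous automorphisms of some $L[[s^{1/e}]]$ which fix $\C$ and the powers of $s$, and which reduce to the identity. It acts transitively on the lifts of $\bar a$, by algebraic independence and Hensel's lemma. An element which fixes $\bar a$ fixes $L_0$. By Proposition \ref{rigid}(2),
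\begin{equation}\label{orbit}
\text{every $\Gamma_L$-orbit of discs contains exactly one normalised disc.}
\end{equation}

\subsection{Types and degrees} By Proposition \ref{rigid} and Lemma \ref{generic}, the expansion of a disc at each pole is a generic loop over $K$. It has a \textbf{type} $p_i\in B$. At any other point $w$, part (4) shows that the point $f(w)\in Y$ has codimension at most one. For $E\in\cE$, the \textbf{degree} $\nu_E\in\N$ is the sum of the orders of contact of $f$ with $E$ away from the poles. Types and degrees are invariant under $\Gamma_L$ and independent of $Y$.

By Weierstrass preparation, the divisor of $f(F)$ on $\Spec\cR$ has degree $\ord\gamma(F)$. Summing over the distinct poles, we get
\begin{equation}\label{degree}
v_r(F)=\sum_iv_{p_i}(F)+\sum_{E\in\cE}\nu_E\ord_E(F)\qquad\text{for all }F\in\C(U)^\times.
\end{equation}

\subsection{The parameter ring}\label{parameter} Fix generators of $A$ which include the $x_j$, and an integer $d\gg0$. Suppose that $f$ is normalised and that $\Pi^df(F)$ has no negative powers of $\zeta$ for each generator $F$. Then
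\[f(x_j)=\bar a_jQ_j/\Pi^d,\]
where $Q_j$ is a monic polynomial with reduction $\zeta^{m_j+kd}$.

Now regard the $\zeta_i$ and the lower coefficients $y$ of the $Q_j$ as indeterminates. Since $\C(U)$ is finite over $\C(x)$, the formula defines a unique lift of $\gamma$ with values in $L((\zeta))[[\zeta_1,\dots,\zeta_k,y]]$. Let $\cS$ be the quotient of $L[[\zeta_1,\dots,\zeta_k,y]]$ by the coefficients of the negative powers of $\zeta$ in the series $\Pi^df(F)$. The normalised discs above are the points of $\cS$ with values in $L\{s\}$ and with the given poles.

By Proposition \ref{rigid}(3), every local $L$-algebra map $\cS/(\zeta_1,\dots,\zeta_k)\to L[[s]]$ is constant. So this complete local ring is Artinian, and
\begin{equation}\label{finite}
\cS\text{ is finite over }L[[\zeta_1,\dots,\zeta_k]].
\end{equation}

\section{The algebra of discs and its pointings}\label{secalgebra}

Fix a finite set $S\subset\cE$. For $p,q,r\in B$ and $\nu\in\N^S$, let $N_{pq}^{r\nu}$ be the number of $\Gamma_L$-orbits of discs such that:
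\begin{itemize}
\item they lift a given generic loop of type $r$;
\item they have poles $(0,s)$, of types $(p,q)$;
\item they have degree $\nu_E$ for each $E\in S$.
\end{itemize}
This number is finite by \eqref{orbit} and \eqref{finite}. It does not depend on the $x_j$. Nor does it depend on the loop, since normalised discs are defined over $L_0$, and $(L_0,\gamma)$ is determined by $r$ up to isomorphism.

\begin{thm}\label{algebra}
The vector space $R_S=\bigoplus_{(p,\lambda)\in B\times\Z^S}\Q\,e_{p,\lambda}$, with the product
\[e_{p,\lambda}\,e_{q,\lambda'}=\sum_{r,\nu}N_{pq}^{r\nu}\,e_{r,\lambda+\lambda'+\nu},\]
is a commutative associative algebra with unit $e_{0,0}$.
\end{thm}

\begin{proof}
\textbf{Step 1.} \emph{The sum is finite.} Choose generators $F_i$ of $A$, and $F\in A\setminus0$ with $\ord_EF\ge1$ for all $E\in S$. For $p\neq0$ the valuation $v_p$ has no centre on $U$, so $\min_iv_p(F_i)<0$. For $c\gg0$ the PL function
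\begin{equation}\label{hzero}
h_0(p,\lambda)=c\min_iv_p(F_i)+v_p(F)-\sum_{E\in S}|\lambda_E|
\end{equation}
is thus negative away from the origin. If $N_{pq}^{r\nu}\ne0$, then \eqref{degree} gives
\[h_0(r,\lambda+\lambda'+\nu)\ge h_0(p,\lambda)+h_0(q,\lambda').\]
This leaves finitely many pairs $(r,\nu)$.

\textbf{Step 2.} \emph{Commutativity and unit.} The substitution $\zeta\mapsto s-\zeta$ commutes with $\Gamma_L$, exchanges the poles, and replaces $\gamma$ by a generic loop of the same type. So the product is commutative. A disc of type $0$ at the pole $s$ is regular there. By Proposition \ref{rigid}(3), the only normalised disc of this kind is $\gamma$, which has types $(r,0)$ and degree zero. So $e_{0,0}$ is a unit.

\textbf{Step 3.} \emph{Three poles.} Fix $p_1,p_2,p_3,r,\nu$. Take the ring $\cS$ of \S\ref{parameter} for three poles with $\zeta_1=0$ and with $d$ large. A geometric point of $\cS$ over the generic point of $L[[\zeta_2,\zeta_3]]$ gives a map $A\to\cS'[[\zeta]][1/\Pi]$, where $\cS'$ is a domain finite over $L[[\zeta_2,\zeta_3]]$. It has valuations at the three poles and degrees along $S$, defined as before. Let $M$ be the number of geometric points with valuations $v_{p_1},v_{p_2},v_{p_3}$ and degree $\nu$. We show that
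\begin{equation}\label{assoc}
M=\sum_{p}\ \sum_{\nu'+\nu''=\nu}N_{p_1p_2}^{p\nu'}N_{pp_3}^{r\nu''}
\end{equation}
by counting points in the algebraically closed field $K\{t\}[1/t]$, with $(\zeta_2,\zeta_3)=(t,s)$. The same argument with $(\zeta_2,\zeta_3)=(s,s+t)$ computes the other bracketing, and associativity follows.

By \eqref{finite}, each point takes values in $K\{t\}$. Its reduction at $t=0$ is a normalised disc $f_0$ with poles $0$ and $s$. The point itself is a lift $f$ of $f_0$ such that $\Pi^df(F)\in\cR\{t\}$ for the generators $F$, and such that
\begin{equation}\label{norm}
f(x_j)/f_0(x_j)-1\quad\text{involves only negative powers of }\zeta.
\end{equation}
Conversely, for any such lift the series $\Pi^df(x_j)/\bar a_j$ are monic polynomials. By Taylor expansion in $t$ they define a point of $\cS$. The same description holds for $(\zeta_2,\zeta_3)=(0,s)$.

\textbf{Step 4.} \emph{Gluing.} Fix $f_0$, with expansions $\gamma_w$. Let $W$ be the finite set consisting of $0$, $s$, and the points where $f_0$ meets a divisor in $S$ or the exceptional locus of $Y^\circ\to U$. Put $\cR_W=\cR[(\zeta-w)^{-1}:w\in W]$.

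For $w\in W$, the group $\Gamma_K$, with parameter $t$, acts on lifts $A\to K((\zeta-w))\{t\}$ of $\gamma_w$. If $w$ is a pole, put $\Gamma_w=\Gamma_K$. Otherwise, let $\Gamma_w$ be generated by $\Gamma_K$ and the translations of $\zeta$ by small elements of $K\{t\}$. Proposition \ref{rigid}(4) says that the infinitesimal action of $\Gamma_w$ on $\gamma_w$ has image $\cT_w$.

\emph{Claim. Choose a $\Gamma_w$-orbit of lifts for each $w\in W$. Then there is a lift $f\colon A\to\cR_W\{t\}$ of $f_0$ which satisfies \eqref{norm} and whose expansions lie in these orbits. It is unique if each orbit either contains the constant lift $\gamma_w$, or consists of discs at a pole.}

We build $f$ and representatives $g_w$ order by order. Suppose that they agree modulo $t^k$. The map $f_0$ sends the affine scheme $\Spec\cR_W$ to the smooth locus of $U$, so $f$ extends to the next order. Its difference from $g_w$ is $t^k$ times an element of $\cT_w[(\zeta-w)^{-1}]$.

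There is a section $\sigma$ of $f_0^*\cT$ over $\cR_W$ with these polar parts. By Proposition \ref{rigid}(1) we can also prescribe $\sigma_+$. Correcting $f$ by $-t^k\sigma$, we achieve \eqref{norm} to this order, and the remaining differences lie in $\cT_w$. We remove them by applying to $g_w$ an element of $\Gamma_w$ congruent to the identity modulo $t^k$. The process converges.

For uniqueness, let $f$ and $f'$ be two such lifts which agree modulo $t^k$, with leading difference $t^k\sigma$. Then $\sigma_+=0$, so it suffices to show that $\sigma$ is regular at each $w\in W$. Acting on both expansions by one element of $\Gamma_w$ does not change $\sigma$. We may therefore assume that the first expansion $g$ is constant or is a normalised disc. Every infinitesimal element of $\Gamma_w$ which kills $\gamma_w$ then kills $g$, by Proposition \ref{rigid}(2).

Write the second expansion as $\tau g$. If $\tau$ first differs from the identity at an order less than $k$, its leading term kills $\gamma_w$, hence $g$. We can remove that term by composing with an exponential, without changing $\tau g$. So we may assume $\tau\equiv\mathrm{id}\bmod t^k$, and then $\sigma\in\cT_w$. This proves the claim.

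\textbf{Step 5.} \emph{Nothing happens away from the collision.} Let $w\in W\setminus\{0\}$, and let $g$ be a lift of $\gamma_w$ with values in $K[[\zeta-w]]\{t\}[(\zeta-s)^{-1}]$. Glue its orbit to the constant orbits at the other points of $W$. For $d$ large, the result is a $K\{t\}$-point of $\cS$ with $(\zeta_2,\zeta_3)=(0,s)$. That fibre of $\cS$ is finite over $K$, so the point is constant in $t$. Hence $g$ lies in the orbit of the constant lift.

Now let $f$ be a point as in Step 3 with reduction $f_0$. By the previous paragraph, it has the same valuation at $s$ as $f_0$, and the same contacts with $S$ near each $w\neq0$. Its expansion at $0$ is a disc over $K$ with poles $(0,t)$ which lifts the generic loop $\gamma_0$. By the claim, taking this expansion gives a bijection from the points with reduction $f_0$ and valuations $v_{p_1},v_{p_2}$ at $0,t$ to the $\Gamma_K$-orbits of such discs of types $(p_1,p_2)$. The degree of $f$ is the sum of the degrees of this disc and of $f_0$. This proves \eqref{assoc}.
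\end{proof}

Let $\iota$ be a chart with $\cE_\iota\subset S$. Each $E\in S\setminus\cE_\iota$ is defined on the torus by an irreducible Laurent polynomial $F_E$. Identify $B$ with $\Z^n$ by $\iota$, and consider the bijection
\[\alpha_\iota(p,\lambda)=\Big(p,\ (\lambda_E)_{E\in\cE_\iota},\ \big(\lambda_E-v_p(F_E)\big)_{E\in S\setminus\cE_\iota}\Big)\in\Z^n\times\Z^S.\]
A pointing of $R_S$ is \textbf{adapted} to $\iota$ if it differs from $\alpha_\iota$ by a linear isomorphism.

\begin{prop}\label{pointed}
Adapted pointings exist. Pointings adapted to two charts differ by a PL map. The function $h_0$ of \eqref{hzero} is a bound, and so is $h_F(p,\lambda)=v_p(F)$ for each $F\in A\setminus0$.
\end{prop}

\begin{proof}
Apply \eqref{degree} to the $z_j$ and the $F_E$. If $N_{pq}^{r\nu}\neq0$, we get
\[\alpha_\iota(r,\lambda+\lambda'+\nu)=\alpha_\iota(p,\lambda)+\alpha_\iota(q,\lambda')+\sum_{E\in\cE_\iota}\nu_E\,d_E,\]
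where $d_E=\big((\ord_Ez_j)_j,\ \varepsilon_E,\ (-\ord_EF_{E'})_{E'}\big)$. The middle entries show that the $d_E$ extend to a basis of the lattice. We take coordinates in such a basis.

It remains to show that exactly one orbit of discs of types $(p,q)$ has $\nu_E=0$ for all $E\in\cE_\iota$. For such a disc, $f(z_j)$ has no zeros or poles apart from $0$ and $s$. Hence
\[f(z_j)=a_j\,\zeta^{p_j}(\zeta-s)^{q_j},\]
with $a_j$ a unit of $L[[\zeta]]\{s\}$, and $r=p+q$. The reduction of $a$ is prescribed by the generic loop, so these maps form a single $\Gamma_L$-orbit. Conversely, they are discs of types $(p,q)$, because $A\subset\C[z^{\pm1}]$. They have degree zero along $\cE_\iota$, because those divisors have no centre on the torus (\S\ref{charts}).

The second assertion is clear from the formula for $\alpha_\iota$. The third follows from \eqref{degree}.
\end{proof}

\section{The positive model and the dual complex}\label{secmodel}

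\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1.} \emph{Construction.} Given charts $\iota$ and $\iota'$, choose a finite set $S\supset\cE_\iota\cup\cE_{\iota'}$. Choose pointings $\alpha$ and $\beta$ of $R_S$ adapted to them. Theorem \ref{lifting} applies by Proposition \ref{pointed}.

The source and the target of $\Phi_{\beta\alpha}$ are tori. Both contain $\Gm^S$, corresponding to the sublattice $0\times\Z^S$. The projection $(p,\lambda)\mapsto p$ and the two charts identify the quotients with $\Gm^n$. The coordinates of $\beta$ satisfy
\[\beta_j(p,\lambda+\lambda')=\beta_j(p,\lambda)+\beta_j(0,\lambda'),\]
and so do those of $\alpha$. By Theorem \ref{lifting}(1), $\Phi_{\beta\alpha}$ is therefore $\Gm^S$-equivariant. Let $\mu_{\iota'\iota}$ be the induced map of the quotients.

Its components are ratios of positive Laurent polynomials of equal $\Gm^S$-weight. Dividing numerator and denominator by a monomial shows that it is subtraction-free. Its tropicalisation is induced by $\beta\circ\alpha^{-1}$, so it is the change of identification $B\simeq\Z^n$. This is the tropicalisation of $\iota'^{-1}\circ\iota$.

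For $F\in A\setminus0$ put $F_\iota^+=\Theta^\alpha_{h_F}$. As $h_F$ does not depend on $\lambda$, this is a Laurent polynomial on $\Gm^n$. Its tropicalisation is $p\mapsto v_p(F)$, so its Newton polytope is that of $F\circ\iota$. Theorem \ref{lifting}(3) gives $F^+_\iota=F^+_{\iota'}\circ\mu_{\iota'\iota}$.

\textbf{Step 2.} \emph{Independence of the choices.} Two pointings adapted to the same chart differ by a linear map which preserves $p$. By Theorem \ref{lifting}(2), the corresponding $\Phi$ is monomial and induces the identity on $\Gm^n$. So the choice of pointings is irrelevant.

Next, let $S'=S\cup\{E\}$ with $E\notin S$, and put
\[\kappa(p,\lambda)=\sum_{E'\in S'}\lambda_{E'}\ord_{E'}(F_E)-v_p(F_E).\]
By \eqref{degree}, $\kappa$ is a grading of $R_{S'}$. It identifies $R_{S'}$ with $R_S[y^{\pm1}]$, and its basis with the elements $e_{p,\lambda}y^\kappa$. Factoring $F_E$ in either chart shows that $\kappa$ is linear in both $\alpha_\iota$ and $\alpha_{\iota'}$. So $(\alpha,\kappa)$ and $(\beta,\kappa)$ are adapted pointings.

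For a bound pulled back from $R_S$, condition \eqref{solution} for $y^{\pm1}$ forces the last entry of $m$ to be $0$ and the last entry of $b$ to be $1$. The remaining conditions are those for $R_S$. Hence the Laurent polynomials $\Theta_h$ are unchanged, and so are $\mu_{\iota'\iota}$ and $F_\iota^+$.

\textbf{Step 3.} \emph{Conclusion.} For three charts we can now use a single set $S$. The cocycle condition then follows from Theorem \ref{lifting}. An automorphism $g$ of $U$ preserves generic loops, discs and their orbits. It thus induces an isomorphism $R_S\simeq R_{gS}$ which preserves the bases and carries pointings adapted to $\iota$ to pointings adapted to $g\iota$. This gives (4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{ball}]
The maps $\mu_{\iota'\iota}$ and their inverses are subtraction-free, so they are real-analytic diffeomorphisms of $\R_{>0}^n$. Compactify $\R^n_{>0}$ radially in the coordinates $\xi=-\log z$. By \eqref{bounded} and Theorem \ref{main}(2), each $\mu_{\iota'\iota}$ extends to a homeomorphism of the closed ball. On the boundary it is the transition map of $\cD(U)$. Identifying the balls of all charts gives a canonical ball with boundary $\cD(U)$.

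In a fixed chart $\iota$, let $g\in\Aut(U)$ act by $\mu_{\iota,g\iota}$. This is an action, because
\[\mu_{\iota,g\iota}\circ\mu_{\iota,g'\iota}=\mu_{\iota,g\iota}\circ\mu_{g\iota,gg'\iota}=\mu_{\iota,gg'\iota}.\]
On the boundary it is given by the tropicalisation of $\iota^{-1}g\iota$, which is the natural action on $\cD(U)$.

Let $G\subset\Aut(U)$ be finite, and let $F$ be a general linear combination of generators of $A$. Then $v_p(F)<0$ for all $p\neq0$. By Theorem \ref{main}(3) and (4), the sum $\sum_{g\in G}(F\circ g)^+_\iota$ is a $G$-invariant Laurent polynomial. Its coefficients are non-negative, and its Newton polytope contains $0$ in its interior. So it is proper on $\R^n_{>0}$, and its only critical point is a non-degenerate minimum. The equivariant Morse lemma and an invariant gradient flow identify $\R^n_{>0}$ with the tangent representation at that point.
\end{proof}

\begin{exam}\label{example}
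Let $f(x,y)$ be a Laurent polynomial defining a smooth curve of geometric genus one with non-real $j$-invariant, and let
\[U=\{uv=f(x,y)\}\subset\mathbb{A}^2\times\Gm^2 .\]
This smooth threefold has the charts $(x,y,u)$ and $(x,y,v)$, and the volume form $\dlog x\wedge\dlog y\wedge\dlog u$. The projection to $\Gm^2$ is determined by the units of $U$, and its discriminant is the curve $f=0$. So $U$ is not isomorphic to its complex conjugate, and it has no real structure.

By Theorem \ref{lifting}(2), a regular function which is a monomial in a chart keeps that expression in the positive model. The two charts of the model are therefore related by
\[(x,y,u)\longmapsto\big(x,\ y,\ f^+(x,y)/u\big),\]
where $f^+$ has non-negative integer coefficients and the Newton polygon of $f$. The change of coefficients in Theorem \ref{main} is thus unavoidable: positivity cannot in general be reached by a change of coordinates on $U$.
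\end{exam}

\end{document}
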